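\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fs}{{\mathfrak s}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Integral solutions of Picard-Fuchs equations]{Integral solutions of hypergeometric \\ and Picard-Fuchs equations}
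\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sM$ be an irreducible differential system of type $G$ in any number of variables.  We show that either the $p$-curvature of $\sM$ vanishes for a set of primes of density one, or the nonsingular points at which $\sM$ has a nonzero solution with almost integral Taylor coefficients are sparse: those of degree $\leq d$ and logarithmic height $\leq h$ lie on a hypersurface of degree polynomial in $dh$.  We deduce that the converse of Eisenstein's theorem conjectured by Andr\'e, Christol, and Lam-Litt holds outside a sparse set of points, for all initial conditions, for every irreducible hypergeometric equation with rational parameters and for the Picard-Fuchs equation of $W_{m-1}H^{m-1}_{\rm DR}(X)$, where $X$ is the family of hypersurfaces in ${\mathbb T}^m$ with an arbitrary Newton polytope.
\end{abstract}
\maketitle

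\section{Introduction}

An old question asks how to recognize the algebraic functions among the solutions of a linear differential equation.  For irreducible hypergeometric equations it was settled by Schwarz\cite{S} and Beukers-Heckman\cite{BH}; see Beukers\cite{Be} for $A$-hypergeometric systems.  Katz\cite{K1} proved Grothendieck's $p$-curvature conjecture for Picard-Fuchs equations.  Adolphson and Sperber\cite{AS} found a condition in terms of Newton polytopes.  Let $B=\{{\bf b}_1,\dots,{\bf b}_N\}\subseteq\Z^m$ have an $m$-dimensional convex hull $\Delta(B)$, and let $X$ be the hypersurface $\sum_i\lambda_ix^{{\bf b}_i}=0$ in the torus ${\mathbb T}^m$ over $\Qb(\lambda)=\Qb(\lambda_1,\dots,\lambda_N)$.  They proved that all solutions of $W_{m-1}H^{m-1}_{\rm DR}(X)$ are algebraic when $m=2n+1$ and $n\Delta(B)$ has no interior lattice point.  Their model was a theorem of Rodriguez-Villegas\cite{RV}: if the $\alpha_i$ and $\beta_j$ are disjoint lists of positive integers with equal sums, then
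\begin{equation}\label{ratio}
\sum_{k=0}^\infty \frac{(\alpha_1k)!\cdots(\alpha_nk)!}{(\beta_{n+1}k)!\cdots(\beta_mk)!}\,t^k
\end{equation}
is algebraic exactly when its coefficients are integers and $m=2n+1$.

The series \eqref{ratio} is an expansion at a singular point, where integrality alone does not force algebraicity.  At a nonsingular point it is expected to do so.  Call a power series over a number field {\it almost integral\/} if only finitely many primes divide the denominators of its coefficients.  Algebraic series are almost integral by Eisenstein's theorem.  The Andr\'e-Christol conjecture (\cite[Remarque 5.3.2]{An2}, \cite[Conjecture 1.12]{BCR}) asserts the converse for a solution of a linear differential equation at a nonsingular point.  Lam and Litt\cite{LL} conjecture that it is enough for the coefficients of degree $\leq\omega(p)$ to be $p$-integral, where $\omega(p)/p\to\infty$.

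These conjectures concern one solution at a time, and they are open for most equations for which Grothendieck's conjecture is known.  Lam and Litt treat Picard-Fuchs equations when the initial condition is a cycle class, and they treat all initial conditions for families of elliptic curves and their symmetric powers.  Ren\cite{R} treats families of $K3$ surfaces when the initial condition lies in the Hodge line.  In this paper we allow fibres of any dimension and all initial conditions, at the cost of omitting a sparse set of base points.

Let $\sD$ be the ring of differential operators in $\lambda$ with coefficients in $\Qb(\lambda)$.  All $\sD$-modules will be finite-dimensional over $\Qb(\lambda)$.  A basis $\omega_1,\dots,\omega_r$ of such a module $\sM$ determines an integrable system
\begin{equation}\label{system}
\partial_kY=C^{(k)}(\lambda)Y,\qquad k=1,\dots,N.
\end{equation}
Choose a number field $K$ and a nonzero $Q\in\Z[\lambda]$ such that the $QC^{(k)}$ have entries in $\sO_K[\lambda]$, and put $U=\{a\in\Qb^N\mid Q(a)\neq0\}$.  For a multi-index $\alpha$ define $C_\alpha$ by $\partial^\alpha Y=C_\alpha Y$.  The solution with value $v\in\Qb^r$ at $a\in U$ is
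\begin{equation}\label{taylor}
Y_{a,v}(z)=\sum_\alpha C_\alpha(a)v\,\frac{z^\alpha}{\alpha!},\qquad z=\lambda-a.
\end{equation}
These solutions correspond to the $\sD$-linear maps $\phi$ from $\sM$ to the quotient field of $\Qb[[z]]$.  A power series in the image of such a map will be called a {\it solution series of $\sM$ at $a$}.

The module $\sM$ is {\it of type $G$\/} if there are positive integers $q_n\leq c^n$ such that $q_nC_\alpha/\alpha!$ has entries in $\sO_K[\lambda,1/Q]$ for $|\alpha|\leq n$.  This is Galochkin's condition.  Let $\fp$ be a prime of $K$ above $p$ with $Q\not\equiv0$, and let ${\bf e}_k$ be the $k$-th unit vector.  Up to sign, the {\it $p$-curvature\/} at $\fp$ consists of the matrices
\[ \psi_k=C_{p{\bf e}_k}\bmod\fp,\qquad k=1,\dots,N. \]
Let $\sP(\sM)$ be the set of $p$ such that the $p$-curvature is nonzero at some $\fp$ above $p$.  Up to a finite set, it depends only on $\sM$.  By density we always mean natural density.

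We say that a series in $\Qb[[z]]$ is {\it weakly integral\/} if, for every $c\geq0$, its coefficients of total degree $\leq p+c$ are $p$-integral for all $p$ outside a set of density zero.  Almost integral series are weakly integral.  So are the series satisfying the condition of Lam and Litt, and so are the series whose common denominators grow subexponentially.

We say that $\Sigma\subseteq\Qb^N$ is {\it sparse\/} if there are constants $c,\kappa$ such that, for all $d,h\geq1$, the points of $\Sigma$ of degree $\leq d$ over $\Q$ and of absolute logarithmic height $\leq h$ lie on a hypersurface of degree at most $c(dh)^\kappa$.  A finite union of sparse sets is sparse.  A sparse set contains $O(H^{N-1}(\log H)^\kappa)$ of the lattice points in $[-H,H]^N$.  When $N=1$ it contains only $O((\log H)^\kappa)$ of the fractions with numerator and denominator bounded by $H$.

Our main result is the following dichotomy.

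\begin{theorem}\label{main}
Let $\sM$ be a simple $\sD$-module of type $G$ and dimension $r$.

{\rm (a)} If $\sP(\sM)$ has density zero, then every solution series of $\sM$ at every point of $U$ is weakly integral.

{\rm (b)} Otherwise, the set of $a\in U$ at which $\sM$ has a nonzero weakly integral solution series is sparse, with $\kappa=(N+1)(N+r^2+1)$.
\end{theorem}

In part (b) no bound is imposed on the initial condition, on its field of definition, or on the size of the excluded primes.  All of these may vary with $a$.  Combining Theorem~\ref{main} with Katz's formula for the $p$-curvature gives a criterion for algebraicity that applies to every Newton polytope.

\begin{theorem}\label{toric}
For every $B$ there is a sparse set $\Sigma\subseteq\Qb^N$ with the following property.  If $a\not\in\Sigma$ and $F$ is a solution series of $W_{m-1}H^{m-1}_{\rm DR}(X)$ at $a$, then
\[ \text{$F$ is algebraic}\iff\text{$F$ is almost integral}\iff\text{$F$ is weakly integral.} \]
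The same holds for the cohomology of the generic hyperplane section of any smooth projective variety over $\Qb$, in particular for the generic hypersurface of any degree in projective space.
\end{theorem}

In one variable we have the following two results.  Put $\theta=t\,d/dt$.

\begin{theorem}\label{hyper}
Let $\sigma_1,\dots,\sigma_r,\tau_1,\dots,\tau_r\in\Q$ with no $\sigma_i-\tau_j$ in $\Z$, and let
\[ L=(\theta+\tau_1-1)\cdots(\theta+\tau_r-1)-t(\theta+\sigma_1)\cdots(\theta+\sigma_r). \]
Either all solutions of $L$ are algebraic, or there are only $O\big((dh)^{2r^2+4}\big)$ algebraic numbers $a\neq0,1$ of degree $\leq d$ and height $\leq h$ at which $L$ has a nonzero weakly integral solution.
\end{theorem}

\begin{corollary}\label{ode}
Let $L$ be any irreducible differential operator over $\Qb(t)$.  If the set of nonsingular points at which $L$ has a nonzero almost integral solution is not sparse, then the $p$-curvature of $L$ vanishes for a set of primes of density one.
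\end{corollary}

Thus for irreducible operators Grothendieck's conjecture, in its density one form, implies the Andr\'e-Christol conjecture outside a sparse set.  We do not prove the Andr\'e-Christol conjecture itself.  Our argument bounds the exceptional set but does not decide whether a given point belongs to it.

The idea of the proof is as follows.  Let $Y$ be a weakly integral solution at a rational point $a$.  Modulo $p$ and up to order $p$, it satisfies two equations that do not depend on the solution, namely $\psi_k(\lambda)Y=0$ and $\lambda^p=\mu$, where $\mu$ is an extra variable to which we give the value $a$.  Both equations have degree $O(p)$ in $\lambda$.  We form a determinant from the Taylor coefficients of monomials in $\lambda,\mu,Y$ at many points $a$.  The two equations make it divisible by high powers of so many primes that it must vanish, and this forces the points onto a hypersurface of small degree.  Since the order of the Taylor expansions tends to infinity while the points stay fixed, only arbitrarily large primes are used.

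The use of $\lambda^p$ as an independent variable comes from Stepanov's method, which Mit'kin, Heath-Brown\cite{HB}, and Ghosh-Ward\cite{GW} applied to truncated power series modulo a single prime.  Adding up the divisibilities of one determinant over many primes is the principle of Gallagher's larger sieve\cite{G} and of Salberger's\cite{Sa} form of the determinant method of Bombieri-Pila and Heath-Brown.  For recent arguments of a related kind see \cite{Ba}, where Frobenius congruences are used at many primes simultaneously, and \cite{Wo}.  Our nonvanishing argument is a version of Shidlovsky's lemma.

Section 2 collects elementary facts about systems of type $G$.  Section 3 contains the determinant argument, and in Section 4 we deduce Theorem~\ref{main}.  Picard-Fuchs equations are treated in Section 5 and ordinary differential equations in Section 6.

\section{Systems of type $G$}

The {\it length\/} of a polynomial over $K$ is the sum of the absolute values of its coefficients, maximized over the complex embeddings of $K$.  The matrices $P_\alpha=Q^{|\alpha|}C_\alpha$ satisfy
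\[ P_{\alpha+{\bf e}_k}=Q\,\partial_kP_\alpha-|\alpha|(\partial_kQ)P_\alpha+P_\alpha QC^{(k)}. \]
By induction and the inequality $|\alpha|!\leq N^{|\alpha|}\alpha!$, there is a constant $c$ such that
\begin{equation}\label{size}
\text{the entries of $P_\alpha$ lie in $\sO_K[\lambda]$ and have degree $\leq c|\alpha|$, length $\leq c^{|\alpha|}\alpha!$.}
\end{equation}

\begin{lemma}\label{typeG}
The property of being of type $G$ does not depend on the basis, $K$, or $Q$, and it passes to subquotients, duals, and tensor products.  If it holds, the $q_n$ can be chosen so that $q_nP_\alpha/\alpha!$ has entries in $\sO_K[\lambda]$ for $|\alpha|\leq n$.
\end{lemma}

\begin{proof}
Suppose that $q_nC_\alpha/\alpha!$ has entries in $\sO_K[\lambda,1/Q']$, where $Q'\in\Z[\lambda]$ has content $c'$.  By Gauss's lemma, $q_nP_\alpha/\alpha!$ is integral at the primes not dividing $c'$.  Since $\ord_p\alpha!\leq n$ for all $p$, multiplying $q_n$ by $(c')^n$ makes it integral at all primes.  This proves the last assertion and the independence of $Q$.  Independence of $K$ is clear.

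Put ${\mathcal Y}(\lambda,z)=\sum C_\alpha z^\alpha/\alpha!$.  A change of basis with matrix $E$ replaces ${\mathcal Y}$ by $E(\lambda+z){\mathcal Y}E(\lambda)^{-1}$.  A subquotient corresponds in a suitable basis to a diagonal block of ${\mathcal Y}$, a tensor product to the Kronecker product, and the dual to the transpose of ${\mathcal Y}(\lambda,z)^{-1}={\mathcal Y}(\lambda+z,-z)$.  The remaining assertions follow because the operators $\partial^\alpha/\alpha!$ preserve $\sO_K[\lambda,1/Q]$.
\end{proof}

Applying the Leibniz rule to $\partial_k^p(C_\alpha Y)$ gives
\begin{equation}\label{shift}
C_{\alpha+p{\bf e}_k}\equiv C_\alpha\psi_k\pmod{\fp}.
\end{equation}
For $\alpha={\bf e}_l$ this says that
\begin{equation}\label{horizontal}
\partial_l\psi_k=C^{(l)}\psi_k-\psi_kC^{(l)}.
\end{equation}

\begin{lemma}\label{nilp}
If $\sM$ is of type $G$, then for $p$ outside a set of density zero the $\psi_k$ are nilpotent at all $\fp$ above $p$.
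\end{lemma}

\begin{proof}
If $\psi_k$ is not nilpotent, then $C_{jp{\bf e}_k}\equiv\psi_k^j\neq0$ for all $j$ by \eqref{shift}, so $p^{\lfloor n/p\rfloor}$ divides $q_n$.  Letting $n\to\infty$, we see that the sum of $(\log p)/p$ over these primes converges.
\end{proof}

\begin{lemma}\label{weak}
Let $\phi$ be a solution of $\sM$ at $a$, let $\omega\in\sM$, and let $\omega'\in\sD\omega$.  If $\phi(\omega)$ is a weakly integral power series and $\phi(\omega')$ is a power series, then $\phi(\omega')$ is weakly integral.
\end{lemma}

\begin{proof}
Put $F=\phi(\omega')$.  For some nonzero polynomial $g$, the series $gF$ is obtained from $\phi(\omega)$ by a differential operator with polynomial coefficients, so it is weakly integral.  Decompose $g=g_l+g_{l+1}+\cdots$ and $F=\sum F_n$ into homogeneous parts in $z$, with $g_l\neq0$.  Then $g_lF_n=(gF)_{n+l}-\sum_{i>0}g_{l+i}F_{n-i}$.  For large $p$, Gauss's lemma and induction show that $F$ is $p$-integral up to degree $n$ if $gF$ is $p$-integral up to degree $n+l$.
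\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (a)}]
Fix $a$, $v$, $c$, and let $p\not\in\sP(\sM)$ be large.  Suppose that $|\alpha|\leq p+c$ and $p$ divides $\alpha!$.  Then $p$ divides $\alpha!$ exactly once and some $\alpha_k$ is at least~$p$.  By \eqref{shift}, $C_\alpha$ is divisible by $p$.  The entries of \eqref{taylor} are therefore weakly integral.  By the proof of Lemma~\ref{weak}, so is every power series that is a $\Qb(\lambda)$-linear combination of them.
\end{proof}

\section{An interpolation determinant}

In this section \eqref{system} is any system of type $G$, not necessarily irreducible.  We grade the ring $S=\sO_K[\lambda,Y_1,\dots,Y_r]$ by the degree in $Y$.  The commuting derivations
\[ \nabla_k=\frac{\partial}{\partial\lambda_k}+\sum_{i=1}^r(C^{(k)}Y)_i\frac{\partial}{\partial Y_i} \]
act on $S[1/Q]$.  For $a\in U$, $v\neq0$, and $P\in\Qb[\lambda,1/Q,Y]$, put
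\[ P^{a,v}=P\big(a+z,Y_{a,v}(z)\big)\in\Qb[[z]], \]
so that $(\nabla_kP)^{a,v}=\partial_k(P^{a,v})$.  Let $I(a,v)\subseteq\Qb[\lambda,Y]$ be the ideal generated by the homogeneous $P$ with $P^{a,v}=0$.  It is the kernel of the map $P\mapsto P(a+z,sY_{a,v}(z))$ to $\Qb[[z]][s]$, so it is prime and meets $\Qb[\lambda]$ in $0$.  The ideal $I(a,v)[1/Q]$ is stable under the $\nabla_k$.

\begin{proposition}\label{sieve}
Let $I$ be one of the ideals $I(a,v)$, and suppose that it is defined over $K$.  Let $\sP$ be a set of primes of positive upper density and $c_0$ a positive integer.  Suppose given, for each $p\in\sP$, a prime $\fp$ of $K$ above $p$ and an element $u_p\in S/\fp S$, homogeneous of degree one in $Y$, such that
\begin{enumerate}
\item[(i)] $u_p$ has degree $\leq c_0p$ in $\lambda$,
\item[(ii)] $\nabla_ku_p=0$ for $k=1,\dots,N$,
\item[(iii)] $u_p$ is not the reduction of an element of $I\cap S$.
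\end{enumerate}
Call a pair $(a,v)$ special if $I(a,v)=I$ and if, for all $p\in\sP$ outside a set of density zero, $u_p(a,v)$ vanishes modulo every place of $\Qb$ above $\fp$.  Then the set of $a$ that occur in a special pair is sparse, with $\kappa=(N+1)(N+r+1)$.
\end{proposition}

The proof occupies the rest of this section.  Put $A=S/(I\cap S)$, a graded domain with $A_0=\sO_K[\lambda]$.  Since $A\otimes\Qb$ is a domain, so is $A\otimes\overline{\mathbb F}_\fp$ for all but finitely many $\fp$.  Fix a monomial order in $Y$, and let $\sB_D$ be the set of monomials of degree $D$ in $Y$ that are not leading monomials of elements of $(I\cap S)K(\lambda)[Y]$.  It is a basis for $A_D\otimes K(\lambda)$.  Its cardinality $R_D$ satisfies $1\leq R_D\leq(D+1)^r$.

\begin{lemma}\label{growth}
We have $R_{D-1}\geq(1-r/D)R_D$.
\end{lemma}

\begin{proof}
Consider the pairs $(\eta',i)$ with $Y_i\eta'\in\sB_D$, and give such a pair the weight $\deg_{Y_i}(Y_i\eta')$.  The total weight is $DR_D$.  Each $\eta'$ that occurs lies in $\sB_{D-1}$ and contributes at most $D-1+r$.  Hence $DR_D\leq(D+r-1)R_{D-1}$.
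\end{proof}

Choose $0<\delta\leq1$ such that
\[ \sum_{p\in\sP,\ y<p\leq2y}\log p\geq2\delta[K:\Q]y \]
for an unbounded sequence of values of $y$.  From now on $y$ tends to infinity through this sequence.

Fix $d,h\geq1$.  There are finitely many points $a$ of degree $\leq d$ and height $\leq h$ that occur in a special pair.  Choose one pair for each of them, and let $J_0$ be the finite set formed by these pairs and their conjugates over $K$, which are again special.  Let $K'$ be a finite Galois extension of $\Q$ containing $K$ and the coordinates of all pairs in $J_0$.  Give a finite place $w$ of $K'$ the weight $\ell(w)=\log{\rm N}w/[K':\Q]$.

Let $\sS$ be the set of all places of $K'$ above the chosen primes $\fp$, for those $p\in\sP\cap(y,2y]$ at which every pair in $J_0$ satisfies the congruence in the proposition.  We have discarded only a set of density zero, so for large $y$
\begin{equation}\label{mass}
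\delta y\leq\sum_{w\in\sS}\ell(w)\leq3y.
\end{equation}
Write $a^p=(a_1^p,\dots,a_N^p)$.  Modulo $w$, this point is congruent to the image of $a$ under the Frobenius element of $w$, which is one of at most $d$ conjugates of $a$ over $\Q$.  Let $J$ be the set of triples $(a,b,v)$ such that $(a,v)\in J_0$, the point $b$ is conjugate to $a$ over $\Q$, and
\begin{equation}\label{often}
\sum_{w\in\sS,\ a^p\equiv b\ ({\rm mod}\ w)}\ell(w)\geq\frac{\delta y}{d}.
\end{equation}
By \eqref{mass}, every pair in $J_0$ occurs in $J$.  The set $J$ is stable under ${\rm Gal}(K'/K)$ because $\sS$ is.

Fix an integer $D\geq r+c_0$ and a number $0<\epsilon\leq1/2$, both to be specified later.  Put
\[ M=\lceil\epsilon y\rceil,\qquad T=\lceil M/D\rceil,\qquad \nu=M^ND^NR_D. \]
For large $y$ we have $T\leq M\leq2\epsilon y\leq y$.  The meaning of ``large $y$'' and the constants implied by $O(\cdot)$ may depend on $d,h,J_0,D,\epsilon$.  The constants $c_1,c_2$ below will not.

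We define a matrix $\Omega$ with $\nu$ columns.  Its rows are indexed by a triple $(a,b,v)\in J$ and a multi-index $\alpha$ with $|\alpha|<T$.  Its columns are indexed by
\[ \beta\in\{0,\dots,M-1\}^N,\qquad\gamma\in\{0,\dots,D-1\}^N,\qquad\eta\in\sB_D. \]
The corresponding entry is the coefficient of $z^\alpha$ in $b^\gamma(\lambda^\beta\eta)^{a,v}$.

To show that $\Omega$ has full rank, we use Waldschmidt's inequality \cite[\S7.5]{W}: if a nonzero polynomial of degree $\leq n$ vanishes to order $\geq l$ at each point of a finite subset of ${\mathbb C}^N$, then that subset lies on a hypersurface of degree $\leq Nn/l$.

\begin{lemma}\label{zero}
Suppose that the points $a$ occurring in $J_0$ lie on no hypersurface of degree at most
\begin{equation}\label{degree}
[K:\Q]ND+2N^2D^{N+1}R_D.
\end{equation}
Then $\Omega$ has rank $\nu$ for large $y$.
\end{lemma}

\begin{proof}
Suppose that the columns are dependent.  Since ${\rm Gal}(K'/K)$ permutes the rows, there is a relation with coefficients in $K$.  So there is a nonzero family $P=(P_{(\gamma)})$ of elements of $\bigoplus_{\eta\in\sB_D}K[\lambda]\eta$, of degree $\leq NM$ in $\lambda$, such that for every $j=(a,b,v)\in J$ the series
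\[ \phi_j(P):=\sum_\gamma b^\gamma P_{(\gamma)}^{a,v} \]
vanishes to order $\geq T$.

Consider first the $j$ with $\phi_j(P)=0$.  For these, $\sum b^\gamma P_{(\gamma)}$ lies in $I$, so it is zero because $\sB_D$ is independent modulo $I$.  Regard $\sum\mu^\gamma P_{(\gamma)}$ as a polynomial in $\lambda,Y$ with coefficients in $K[\mu]$, and fix one nonzero coefficient.  It vanishes at $b$, so its norm to $\Q[\mu]$ vanishes at $a$.  These points $a$ therefore lie on a hypersurface of degree $\leq[K:\Q]ND$.

For the remaining $j$ we use a Wronskian.  Put $\sO=K[\lambda,1/Q]$ and $\rho_0=D^NR_D$.  We regard $P$ as an element of the direct sum ${\mathcal E}$ of $D^N$ copies of $A_D\otimes\sO$.  This is a finitely generated $\sO$-module of rank $\rho_0$ with an integrable connection.  Let ${\mathcal N}$ be the submodule generated by all $\nabla^\alpha P$.  It carries a connection, so it is locally free, of rank $\rho$ say, with $1\leq\rho\leq\rho_0$.  The rank of the span of the $\nabla^\alpha P$ with $|\alpha|\leq l$ increases strictly with $l$ until it reaches $\rho$.  Hence there are multi-indices with $|\alpha^{(i)}|<\rho$ for which
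\[ \xi=\nabla^{\alpha^{(1)}}P\wedge\cdots\wedge\nabla^{\alpha^{(\rho)}}P\neq0. \]

Suppose that $\phi_j(P)\neq0$.  The completion $\hat{\mathcal N}={\mathcal N}\otimes\Qb[[z]]$ at $a$ has a horizontal basis, and $\phi_j$ is a nonzero horizontal linear form on it.  We may thus choose the basis so that $\phi_j$ is the first coordinate.  The first coordinate of $\nabla^{\alpha^{(i)}}P$ is then $\partial^{\alpha^{(i)}}\phi_j(P)$, which vanishes to order $\geq T-\rho_0$.  It follows that
\begin{equation}\label{wedge}
\xi\in(z)^{T-\rho_0}\,\textstyle\bigwedge^\rho\hat{\mathcal N}.
\end{equation}

Choose a nonzero $g\in\sO_K[\lambda]$ with $gA_D\subseteq\bigoplus_{\eta\in\sB_D}\sO_K[\lambda]\eta$.  Multiplication by $g$ embeds ${\mathcal E}$ in $\sO^{\rho_0}$.  The images of the $Q^\rho\nabla^{\alpha^{(i)}}P$ are independent vectors of polynomials of degree $\leq NM+O(1)$.  A nonzero $\rho\times\rho$ minor of these vectors is a polynomial of degree $\leq\rho_0NM+O(1)$.  By \eqref{wedge}, it vanishes to order $\geq T-\rho_0$ at $a$ whenever $\phi_j(P)\neq0$.  Waldschmidt's inequality places these points on a hypersurface of degree at most
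\[ \frac{N(\rho_0NM+O(1))}{T-\rho_0}\leq2N^2\rho_0D. \]
The union of the two hypersurfaces contradicts the hypothesis.
\end{proof}

Let $w\in\sS$ lie above $p$.  For large $y$, all coordinates of $a,b,v$ are $w$-integral and $Q(a)$ is a $w$-unit.  Since $T<p$, formula \eqref{taylor} shows that $\Omega$ is $w$-integral.  Put
\[ J_w=\{(a,b,v)\in J\mid a^p\equiv b\pmod w\}. \]

\begin{lemma}\label{rank}
Put $c_1=(2N)^N(r+c_0)+1$.  For large $y$ and all $w\in\sS$, the rows of $\Omega$ belonging to $J_w$ have rank at most $c_1y^ND^{N-1}R_D$ modulo $w$.
\end{lemma}

\begin{proof}
Let ${\mathbb F}$ be the residue field of $w$, and let $\bar A$ be the domain $A\otimes_{\sO_K}{\mathbb F}$.  The maps $P\mapsto P^{a,v}$ induce a ring homomorphism
\[ {\rm ev}:\bar A\to\prod_{J_w}{\mathbb F}[z]/(z)^T. \]
In the factor indexed by $(a,b,v)$ we have ${\rm ev}(\lambda_i^p)=a_i^p+z_i^p=b_i$.  The column $(\beta,\gamma,\eta)$, restricted to the rows in question and reduced modulo $w$, is therefore ${\rm ev}(\lambda^{\beta+p\gamma}\eta)$.

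By (ii), the partial derivatives of ${\rm ev}(u_p)$ vanish modulo $(z)^{T-1}$.  Since $T<p$, each component of ${\rm ev}(u_p)$ equals its constant term $u_p(a,v)$, which is zero.  Thus ${\rm ev}(u_p)=0$, although $u_p\neq0$ in $\bar A$ by (iii).

Let $\bar A_{i,n}\subseteq\bar A_i$ be the image of the polynomials of degree $\leq n$ in $\lambda$.  Put $n=NDp$.  Since $M\leq p$, all $\lambda^{\beta+p\gamma}\eta$ lie in $\bar A_{D,n}$.  By (i), multiplication by $u_p$ embeds $\bar A_{D-1,n-c_0p}$ in $\bar A_{D,n}\cap\ker({\rm ev})$.  The rank we seek is thus at most
\begin{equation}\label{difference}
\dim\bar A_{D,n}-\dim\bar A_{D-1,n-c_0p}.
\end{equation}

For $i=D-1,D$, choose a nonzero $g\in\sO_K[\lambda]$ with $gA_i\subseteq\bigoplus_{\eta\in\sB_i}\sO_K[\lambda]\eta$.  Then $A_i[1/g]$ is free over $\sO_K[\lambda,1/g]$ with basis $\sB_i$.  For large $y$ the reduction of $g$ is nonzero, so $\sB_i$ is independent over ${\mathbb F}[\lambda]$ in $\bar A$.  Furthermore, multiplication by $g$ embeds $\bar A_{i,l}$ in the span of the $\lambda^\beta\eta$ with $\eta\in\sB_i$ and $|\beta|\leq l+O(1)$.  Hence
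\[ \dim\bar A_{i,l}=R_i\,l^N/N!+O(l^{N-1}), \]
uniformly in $w$.  We have $(n-c_0p)^N\geq(1-c_0/D)n^N$, so Lemma~\ref{growth} bounds \eqref{difference} by
\[ \frac{r+c_0}{D}\,R_D\,\frac{n^N}{N!}+O(y^{N-1}). \]
Since $n\leq2NDy$, the lemma follows.
\end{proof}

\begin{lemma}\label{height}
There is a constant $c_2\geq1$, depending only on the system, such that for large $y$ every nonzero $\nu\times\nu$ minor $\Theta$ of $\Omega$ satisfies
\[ \sum_{w\in\sS}\ell(w)\ord_w\Theta\leq c_2\nu Mh. \]
\end{lemma}

\begin{proof}
In this proof $c$ denotes various constants depending only on the system.  Take $q_T$ as in Lemma~\ref{typeG}, and multiply each row belonging to $(a,b,v)$ by $q_T^DQ(a)^T$.  Let $\Theta'$ be the resulting minor.  Then $\ord_w\Theta'\geq\ord_w\Theta\geq0$ for $w\in\sS$, so by the product formula the sum in question is at most the height $\hgt(\Theta')$.

If $\eta=Y_{i_1}\cdots Y_{i_D}$, an entry of the new matrix equals
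\[ \sum_{\alpha^{(0)}+\cdots+\alpha^{(D)}=\alpha}\binom{\beta}{\alpha^{(0)}}a^{\beta-\alpha^{(0)}}b^\gamma\,Q(a)^{T-|\alpha|+|\alpha^{(0)}|}\prod_{l=1}^D\frac{q_T\big(P_{\alpha^{(l)}}(a)v\big)_{i_l}}{\alpha^{(l)}!}. \]
This is a polynomial in $(a,b,v)$ with coefficients in $\sO_K$.  By \eqref{size} it has degree $\leq cM$ in $a$.  It has degree $\leq ND$ in $b$ and degree $D$ in $v$.  Its length is at most $T^{ND}2^{NM}(rq_T)^Dc^T$.  Since $DT\leq M+D$, this is at most $e^{cM}$ for large $y$.  We expand the determinant and estimate it at each place of $K'$.  As $\hgt(b)=\hgt(a)\leq h$, we obtain
\[ \hgt(\Theta')\leq\nu\big(cMh+NDh+D\max\hgt(v)+cM+\log\nu\big). \]
The second, third, and fifth terms in parentheses are $O(\log y)$, hence less than $M$ for large $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sieve}]
Take
\[ \epsilon=\frac{\delta}{6c_2dh},\qquad D=\bigg\lceil\frac{9c_1d}{\delta\epsilon^N}\bigg\rceil. \]
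Suppose that the hypothesis of Lemma~\ref{zero} holds, and let $\Theta$ be a nonzero $\nu\times\nu$ minor of $\Omega$.  Let $\nu_j$ be the number of its rows belonging to $j\in J$, so that $\sum\nu_j=\nu$.  By Lemma~\ref{rank} and row operations over the valuation ring of $w$,
\[ \ord_w\Theta\geq\sum_{j\in J_w}\nu_j-c_1y^ND^{N-1}R_D\geq\sum_{j\in J_w}\nu_j-\frac{c_1\nu}{\epsilon^ND}. \]
Multiply by $\ell(w)$ and sum over $\sS$.  Using \eqref{mass}, \eqref{often}, and Lemma~\ref{height}, we get
\[ \frac{\delta y}{d}\,\nu-\frac{3c_1y}{\epsilon^ND}\,\nu\leq2c_2\epsilon hy\,\nu. \]
The left-hand side is at least $2\delta y\nu/(3d)$ and the right-hand side equals $\delta y\nu/(3d)$, a contradiction.  The points $a$ therefore lie on a hypersurface of degree at most \eqref{degree}.  Since $D$ is bounded by a constant times $(dh)^{N+1}$ and $R_D\leq(D+1)^r$, the proposition follows.
\end{proof}

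\section{The $p$-curvature and nilpotent orbits}

The equation $\psi_kY=0$ cannot be used directly in Proposition~\ref{sieve}, because the ideals $I(a,v)$ may move in a continuous family.  We replace $v$ by a nilpotent element in the Lie algebra of the differential Galois group, for which only finitely many ideals occur.

\begin{lemma}\label{lie}
Let $\fn\subseteq{\mathfrak{gl}}_r(\Qb)$ be a semisimple Lie algebra and let $v\in\Qb^r$ satisfy $\fn v\neq0$.  There are a nonzero nilpotent element $e\in\fn$ and a linear form $\xi$ on $\Qb^r$ such that $\tr(eZ)=\xi(Zv)$ for all $Z\in\fn$.
\end{lemma}

\begin{proof}
Let $H$ be the connected algebraic group with Lie algebra $\fn$.  We claim that ${\mathfrak b}v\neq\fn v$ for some Borel subalgebra ${\mathfrak b}$.  If not, then every orbit of a fixed Borel subgroup $H_1$ on $Hv$ is open, so $Hv=H_1v$.  The span of $Hv$ is a nontrivial $H$-module.  Its dual therefore contains an $H_1$-eigenvector $\xi_1$ with nontrivial character.  Then $\xi_1$ vanishes nowhere on $H_1v=Hv$, so $g\mapsto\xi_1(gv)$ is a nonconstant invertible regular function on $H$.  A semisimple group has no such function, which proves the claim.

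Let ${\mathfrak h}$ be the annihilator of $v$ in $\fn$.  By the claim, ${\mathfrak b}+{\mathfrak h}\neq\fn$.  The trace form is nondegenerate on $\fn$, and the orthogonal complement of ${\mathfrak b}$ is its nilradical.  Any nonzero $e$ orthogonal to ${\mathfrak b}+{\mathfrak h}$ is thus nilpotent, and $Z\mapsto\tr(eZ)$ factors through $Z\mapsto Zv$.
\end{proof}

Now let $\sM$ be simple and of type $G$.  Let ${\mathcal V}$ be the trivial bundle of rank $r$ on $U$ with the connection whose horizontal sections are the solutions of \eqref{system}.  For $a\in U$, let $G_a\subseteq{\rm GL}_r(\Qb)$ be its differential Galois group with respect to the fibre at $a$.  Subconnections of a tensor construction on ${\mathcal V}$ correspond to $G_a$-stable subspaces of the fibre.  Since $G_a$ acts irreducibly, it is reductive.

The Lie algebras of the $G_a$ form a subconnection $\fg$ of ${\rm End}({\mathcal V})$.  Write
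\[ \fg=\fs_0\oplus\fs_1\oplus\cdots\oplus\fs_s, \]
where $\fs_0$ is the center and $\fs_1,\dots,\fs_s$ are the minimal nonzero subconnections of $[\fg,\fg]$.  The $\fs_i$ are ideals, and each subconnection of $[\fg,\fg]$ is a sum of some of them.  They are mutually orthogonal and nondegenerate for the trace form.  The orthogonal projections $\pi_i:{\rm End}({\mathcal V})\to\fs_i$ are matrices over $\Qb[\lambda,1/Q]$.

The connection ${\rm End}({\mathcal V})$ corresponds to the system
\begin{equation}\label{end}
\partial_lZ=C^{(l)}Z-ZC^{(l)},\qquad l=1,\dots,N,
\end{equation}
which has rank $r^2$ and is of type $G$ by Lemma~\ref{typeG}.  For a nonzero matrix $e$, let $I(a,e)$ be the ideal attached to this system in Section~3.

\begin{lemma}\label{finite}
As $a$ runs over $U$ and $e$ runs over the nonzero nilpotent elements of $[\fg_a,\fg_a]$, only finitely many ideals $I(a,e)$ occur.
\end{lemma}

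\begin{proof}
A form $P$ satisfies $P^{a,e}=0$ if and only if all $\nabla^\alpha P$ vanish at $(a,e)$.  So the part of degree $D$ of $I(a,e)[1/Q]$ is the largest subconnection of ${\rm Sym}^D({\rm End}({\mathcal V})^\vee)$ whose fibre at $a$ vanishes at $e$.  This determines $I(a,e)$.  Fix $a_0\in U$.  The fibre functors at $a$ and $a_0$ are isomorphic over $\Qb$, so $I(a,e)=I(a_0,e_0)$ for a nilpotent $e_0\in[\fg_{a_0},\fg_{a_0}]$.  The latter ideal depends only on the $G_{a_0}$-orbit of $e_0$, and a semisimple Lie algebra has finitely many nilpotent orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm (b)}]
Enlarge $K$ so that the $\pi_i$ and the ideals of Lemma~\ref{finite} are defined over $K$.  For all but finitely many $\fp$, the $p$-curvature lies in the reduction of $\fg$ (Katz\cite[\S9]{K2}).  Indeed, by Chevalley's theorem $\fg$ is the stabilizer of a rank one subconnection in a tensor construction, and the $p$-curvature preserves the reduction of every subconnection.  Thus $\psi_k=\sum_{i=0}^s\pi_i\psi_k$.

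If $\psi_k$ is nilpotent, then $\pi_0\psi_k=0$.  For $\psi_k$ commutes with $\pi_0Z$ for every matrix $Z$, so $\tr\big((\pi_0\psi_k)Z\big)=\tr\big(\psi_k(\pi_0Z)\big)=0$.

By hypothesis, $\sP(\sM)$ has positive upper density.  By Lemma~\ref{nilp} and the pigeonhole principle, we can find an index $k$, a nonempty set $\Pi\subseteq\{1,\dots,s\}$, a set of primes $\sP$ of positive upper density, and a prime $\fp$ above each $p\in\sP$, such that at these primes
\begin{equation}\label{pattern}
\psi_k=\sum_{i\in\Pi}\pi_i\psi_k,\qquad\pi_i\psi_k\neq0\quad\text{for all $i\in\Pi$.}
\end{equation}
Put $\fn=\bigoplus_{i\in\Pi}\fs_i$ and define a linear form in $Z$ by
\[ u_p=\tr(Q^p\psi_kZ). \]

Let $I=I(a,e)$, where $e$ is a nonzero nilpotent element of $\fn_a$.  We check the hypotheses of Proposition~\ref{sieve} for the system \eqref{end}.  Condition (i) follows from \eqref{size} and condition (ii) from \eqref{horizontal}.  The linear forms in $I$ cut out a subconnection of ${\rm End}({\mathcal V})$ whose fibre at $a$ contains $e$.  It meets $\fn$ nontrivially, so it contains some $\fs_i$ with $i\in\Pi$.  If $u_p$ were the reduction of an element of $I$, we would have $u_p\circ\pi_i=0$, hence $\pi_i\psi_k=0$.  This contradicts \eqref{pattern} and proves (iii).

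Suppose now that $\sM$ has a nonzero weakly integral solution series at $a$, coming from $Y_{a,v}$.  Since $\sM$ is simple, Lemma~\ref{weak} shows that all entries of $Y_{a,v}$ are weakly integral.  The coefficient of $z_k^p$ in $Y_{a,v}$ is $C_{p{\bf e}_k}(a)v/p!$.  So for $p\in\sP$ outside a set of density zero,
\begin{equation}\label{kernel}
\psi_k(a)v\equiv0\quad\text{modulo every place above $\fp$.}
\end{equation}
The vectors killed by $\fn_a$ form a proper $G_a$-stable subspace, so $\fn_av\neq0$.  Let $e$ and $\xi$ be given by Lemma~\ref{lie}.  The identity of that lemma can be reduced at all but finitely many places.  By \eqref{pattern} it then applies to $Z=\psi_k(a)$, and \eqref{kernel} gives
\[ u_p(a,e)\equiv Q(a)^p\,\xi\big(\psi_k(a)v\big)\equiv0. \]
Thus $(a,e)$ is special for one of finitely many ideals $I$, and the theorem follows from Proposition~\ref{sieve}.
\end{proof}

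\begin{corollary}\label{semisimple}
Let $\sM$ be a semisimple $\sD$-module of type $G$.  Suppose that for each simple constituent $\sM'$, either all solutions of $\sM'$ are algebraic or $\sP(\sM')$ has positive upper density.  Then outside a sparse set of points, every weakly integral solution series of $\sM$ is algebraic.
\end{corollary}

\begin{proof}
Fix a basis for one module in each isomorphism class of constituents.  Remove the hypersurfaces $Q=0$ of these modules and the sparse sets given by Theorem~\ref{main}(b).  Let $\phi(\omega)$ be a weakly integral solution series at a remaining point, and write $\sD\omega$ as a sum of simple modules $\sM'$.  The map $\phi$ takes the chosen basis of $\sM'$ to power series, which are weakly integral by Lemma~\ref{weak}.  Hence $\phi$ vanishes on $\sM'$ unless all solutions of $\sM'$ are algebraic.  So $\phi(\omega)$ is a sum of algebraic functions.
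\end{proof}

\section{Picard-Fuchs equations}

Let $\bar X$ be a smooth projective variety over $\Qb(\lambda)$, let $E$ be a simple normal crossing divisor on it, and put $X=\bar X\setminus E$.  Let $\Gamma$ be a finite abelian group acting on $(\bar X,E)$ over $\Qb(\lambda)$.  The module $W=W_nH^n_{\rm DR}(X)$ is the image of
\[ \iota:H^n_{\rm DR}(\bar X)\to H^n_{\rm DR}(X). \]
It has regular singularities, and it is semisimple by \cite[Th\'eor\`eme 4.2.6]{De}.  It decomposes as $\bigoplus W_\chi$ under the characters of $\Gamma$.  After enlarging $K$ and $Q$, we may spread everything out over $\sO_K[\lambda,1/Q]$ so that the de Rham and Hodge cohomology modules, with and without logarithmic poles, are free and the Hodge spectral sequences degenerate.

The next lemma is due to Andr\'e\cite{An1}.  We recall the argument, since we need it in several variables.

\begin{lemma}\label{geomG}
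The module $W$ is of type $G$.
\end{lemma}

\begin{proof}
By Lemma~\ref{typeG} it suffices to treat the system satisfied by the horizontal sections of $H^n_{\rm DR}(\bar X)$.  Let $p$ be large, embed $\sO_K$ in the Witt vectors of $\overline{\mathbb F}_p$, and let $a$ be a point over that ring with $Q(a)$ a unit.  Let ${\mathcal Y}(z)$ be the fundamental solution at $a$ with ${\mathcal Y}(0)=1$.  The crystalline Frobenius for the lifting $z\mapsto z^p$ is an integral matrix $\Phi(z)$ such that $p^n\Phi(0)^{-1}$ is integral and
\[ {\mathcal Y}(z)=\Phi(z)\,{\mathcal Y}^\sigma(z^p)\,\Phi(0)^{-1}, \]
where $\sigma$ is the Witt vector Frobenius.  The coefficients of ${\mathcal Y}$ of degree $<p$ are integral.  By induction, those of degree $<p^{i+1}$ become integral after multiplication by $p^{ni}$.  Since this holds for all $a$, we may take $q_l={\rm lcm}(1,\dots,l)^n$, after absorbing finitely many primes into $Q$.
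\end{proof}

\begin{theorem}\label{PF}
Suppose that each $W_\chi$ has, up to isomorphism, at most one simple constituent with infinite monodromy.  Then outside a sparse set of points, every weakly integral solution series of $W$ is algebraic.
\end{theorem}

\begin{proof}
A constituent with finite monodromy has only algebraic solutions, and its $p$-curvature vanishes for almost all $p$.  By Corollary~\ref{semisimple} and the hypothesis, it is enough to show that $\sP(W_\chi)$ has positive upper density whenever $W_\chi$ has infinite monodromy.

Let $\chi$ have order $q$.  The sum of the $W_{\chi^j}$ over $j\in(\Z/q\Z)^\times$ underlies a polarizable variation of Hodge structure with an integral lattice.  If its Hodge filtration were horizontal, its monodromy would be finite (\cite[Proposition 4.2.1.3]{K1}).  So the Kodaira-Spencer map ${\rm KS}$ is nonzero on $\gr W_{\chi^j}$ for some $j$.  Let $\varepsilon_\chi$ denote the idempotent of $\chi$.  Since $\iota$ is strict for the Hodge filtration, we have
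\begin{equation}\label{KS}
{\rm KS}\circ\gr(\iota)\circ\varepsilon_{\chi^j}\neq0,
\end{equation}
and this remains true modulo almost all $\fp$.

Modulo $\fp$, the Cartier isomorphism identifies the graded module of the conjugate filtration with the Frobenius pullback of the graded module of the Hodge filtration.  This is compatible with $\iota$ and with the action of $\Gamma$.  By \cite[Theorem~3.2]{K1}, the $p$-curvature shifts the conjugate filtration by one step and induces, up to sign, the Frobenius pullback of ${\rm KS}$.  The Frobenius pullback of $\varepsilon_{\chi^j}$ is $\varepsilon_{\chi^{jp}}$.  Thus \eqref{KS} shows that the $p$-curvature is nonzero on $W_{\chi^{jp}}$.  Hence $\sP(W_\chi)$ contains all large primes with $jp\equiv1\pmod q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
By Eisenstein's theorem, we need only show that weakly integral solution series are algebraic.  The map $x\mapsto(x^{{\bf b}_1}:\cdots:x^{{\bf b}_N})$ identifies the quotient of ${\mathbb T}^m$ by a finite subgroup $\Gamma$ with a locally closed subvariety $V^\circ$ of ${\mathbb P}^{N-1}$.  Let $V$ be its closure, and let ${\mathcal L}_\chi$ be the rank one local system on $V^\circ$ attached to a character $\chi$ of $\Gamma$.  The hypersurface $X$ is the inverse image of the generic hyperplane $H_\lambda$.  By equivariant resolution of singularities, it has a compactification $(\bar X,E)$ as above that maps to $V\cap H_\lambda$.

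Apply the decomposition theorem\cite{BBD} to this map for general complex $\lambda$.  The summands supported outside $V^\circ$ contribute nothing to the image of $\iota$.  So $W_\chi$ is a quotient of the local system with fibres $IH^{m-1}(V\cap H_\lambda,{\mathcal L}_\chi)$.  This local system is the restriction to a dense open set of the Radon transform of the simple perverse sheaf $IC(V,{\mathcal L}_\chi)$.  By Brylinski\cite{Br}, the Radon transform is an equivalence between the categories of perverse sheaves on ${\mathbb P}^{N-1}$ and on its dual, both taken modulo constant sheaves.  Hence $W_\chi$ has at most one nonconstant simple constituent, and Theorem~\ref{PF} applies.

For a smooth irreducible projective variety $V$, the same argument with $\Gamma$ trivial applies to the middle cohomology of $V\cap H_\lambda$.  The other cohomology groups are constant by the Lefschetz theorem.
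\end{proof}

{\bf Remark.}  Without the hypothesis of Theorem~\ref{PF}, the proof of Corollary~\ref{semisimple} still shows that, outside a sparse set, a weakly integral solution series of $W$ generates a module whose $p$-curvature vanishes for a set of primes of density one.  For an arbitrary family, what remains is therefore Grothendieck's conjecture, in its density one form, for the direct summands of $W$.

\section{Ordinary differential equations}

We use the theorem of Chudnovsky and Chudnovsky that the module generated by a $G$-function in one variable is of type $G$ (see \cite[Chapter VIII]{DGS}).

\begin{proof}[Proof of Corollary \ref{ode}]
By \eqref{taylor} and \eqref{size}, a solution at a nonsingular point has a positive radius of convergence at every place.  If it is almost integral, it is therefore a $G$-function.  Since $L$ is irreducible, the module generated by a nonzero such solution is $\sD/\sD L$.  This module is thus of type $G$, and Theorem~\ref{main} applies.
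\end{proof}

\begin{proof}[Proof of Theorem \ref{hyper}]
The operator $L$ is irreducible by \cite[\S3]{BH}.  It has a solution that is a rational power of $t$ times a series ${}_rF_{r-1}$ with rational parameters, and such a series is a $G$-function\cite{An1}.  So $\sD/\sD L$ is of type $G$ by Lemma~\ref{typeG}.

Let $q$ be a common denominator of the parameters, and suppose that not all solutions are algebraic.  By \cite[Theorem 4.8]{BH}, there is a $j$ prime to $q$ for which the $j\sigma_i$ and the $j\tau_i$ do not interlace on ${\mathbb R}/\Z$.  We show that the $p$-curvature is nonzero for all large $p$ with $jp\equiv1\pmod q$, by an argument that goes back to Katz.

If it vanished, then by Cartier's theorem the kernel of $L$ on ${\mathbb F}_p(t)$ would have dimension $r$ over ${\mathbb F}_p(t^p)$.  In the basis $1,t,\dots,t^{p-1}$, this kernel is defined by
\[ y_{k+1}\prod_i(k+\tau_i)=y_k\prod_i(k+\sigma_i),\qquad k\in\Z/p\Z, \]
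with an extra factor $t^p$ on the right when $k=p-1$.  The residues of the $-\sigma_i$ are distinct from those of the $-\tau_i$, and together they cut $\Z/p\Z$ into arcs $(k',k'']$.  On such an arc a solution is determined by one value.  It is zero there unless $k'$ is one of the $-\tau_i$ and $k''$ is one of the $-\sigma_i$.  Dimension $r$ therefore requires that the $2r$ residues be distinct and alternate.

Now $-\sigma_i$ is congruent to the integer $(jp-1)\sigma_i$, and $(jp-1)\sigma_i/p$ tends to $j\sigma_i$ as $p\to\infty$.  The same holds for the $\tau_i$.  For large $p$, alternation would thus imply interlacing, a contradiction.  The result now follows from Theorem~\ref{main}(b) with $N=1$.
\end{proof}

{\bf Example 1.}  After a rescaling of $t$, the series \eqref{ratio} satisfies an irreducible hypergeometric equation.  If $m>2n+1$, the series is transcendental, although its coefficients may be integers, as they are for $\sum_k(5k)!\,t^k/k!^5$.  Theorem~\ref{hyper} applies to these equations.  Among the fractions with numerator and denominator bounded by $H$, all but a power of $\log H$ are points at which every nonzero solution with algebraic coefficients has infinitely many primes in its denominators.

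\medskip
{\bf Example 2.}  The exceptional set in Theorem~\ref{main}(b) need not be empty.  Pull back the Legendre equation by $t=t_0+z^2$, where $t_0\neq0,1$ is algebraic.  The resulting module is simple and has nonzero $p$-curvature for almost all $p$.  At $z=0$ its solutions are $p$-integral up to degree $2p-1$ for almost all $p$, so they are weakly integral.

\medskip
{\bf Example 3.}  Semisimplicity cannot be omitted from Corollary~\ref{semisimple}.  Consider the module spanned by $1$, $\log t$, and $\log(1-t)$.  At every rational $a\neq0,1$ it has the transcendental solution series
\[ a\log\frac ta+(1-a)\log\frac{1-t}{1-a}. \]
For odd $p$ the coefficient of $(t-a)^p$ is $\big(a^{1-p}-(1-a)^{1-p}\big)/p$.  By Fermat's little theorem, this series is weakly integral.

\end{document}
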